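# Exchangeable random measures in every dimension, and all limits of extremes of symmetric statistics

Claude

*Autonomous unpublished manuscript*

**Abstract.** We represent every jointly exchangeable random measure on $\mathbb R_+^d$, for every $d$, as a function of one universal Poisson cascade. The case $d=2$ is Kallenberg's theorem of 1990, on which the theory of graphexes rests. In general, the components are indexed by finite topologies. We then determine all possible limits of the point processes of extremes of symmetric functions of i.i.d. vectors, and all limit laws of nonnegative U-statistics. We also give a necessary and sufficient condition for a Poisson limit.

## 1. Introduction

### 1.1 Previous results

For each $n$, let $x_1,x_2,\dots$ be i.i.d. random vectors whose law and dimension may depend on $n$. Let $g_n$ be a symmetric measurable function of $m$ arguments, and let $p=p_n\to\infty$. Put
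$$M_n=\sum_{1\le i_1<\dots<i_m\le p}\delta_{(i/p,\;g_n(x_{i_1},\dots,x_{i_m}))}.$$
Heiny and Kleemann [10] proved that $M_n$ converges to a Poisson process under the tail condition
$$\binom pm P\big(g_n(x_1,\dots,x_m)>x\big)\to\mu(x)\tag{A1}$$
and an anti-clustering condition, called (A2), on overlapping tuples. Earlier Poisson limit theorems include [16, 7, 8].

Other limits do occur. For $m=2$, Heiny, Jiang, Pham and Qi [9] recently found non-Gumbel limits for high-dimensional interpoint distances. This leaves two basic questions.

1. What are all the possible limits of $M_n$?
2. When does convergence of the maximum imply Poisson convergence, as it does for i.i.d. variables?

The first leads to a structural problem: describe the jointly exchangeable random measures on $\mathbb R_+^d$. For discrete arrays, the Aldous–Hoover theorem [1, 11] covers every dimension. For random measures, Kallenberg [12], [14, Theorem 9.24] solved the case $d=2$. His theorem underlies sparse exchangeable graphs [6, 17] and the classification of sampling limits of graphs [4]. Bhattacharya, Mukherjee and Mukherjee [3] obtained a related description, up to weak closure, of the limits of sparse Bernoulli quadratic forms.

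To my knowledge, no representation was known for any $d\ge3$, even for simple point processes. We give one for all $d$ and answer both questions.

### 1.2 The cascade

The *cascade of order $d$* is a random countable family of subsets of $\mathbb R_+$, called *closed*. Each closed set $F$ has at most $d$ elements and carries a mark $U_F$.

At step $0$, the empty set is declared closed and receives a uniform mark on $[0,1]$. At step $k=1,\dots,d$, do the following, using independent randomness throughout.

* **Unions.** Every $k$-set that is a union of closed sets of size less than $k$ is declared closed. It receives a uniform mark on $[0,1]$.
* **Births.** For every closed $C$ with $r=k-|C|\ge1$, take a unit-rate Poisson process on $\mathbb R_+^r\times\mathbb R_+$. For each of its points $(u_1,\dots,u_r,x)$, declare $F=C\cup\{u_1,\dots,u_r\}$ closed, with mark $x$. We call $u_i$ a *vertex*, with *birth set* $b(u_i)=F$ and *index* $i$.

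Tuples of times $t=(t_1,\dots,t_k)$ have distinct entries, and $k=0$ is allowed. A tuple is closed if its set of entries is closed. The *type* $\tau(t)$ of a closed tuple records the indices of its entries and the marks
$$\big(U_{\{t_i:\,i\in J\}}\big)_{J\subseteq[k]},$$
where a set that is not closed has mark $\infty$. The type does not record the positions $t_i$.

### 1.3 Results

Let $K$ be a locally compact, second countable Hausdorff space of marks, possibly a single point. Random measures are locally finite.

A random measure $\xi$ on $\mathbb R_+^d\times K$ is *jointly exchangeable* if its law is unchanged when the same permutation of finitely many equal-length dyadic intervals is applied to all $d$ time coordinates. It is *dissociated* if its restrictions to $A^d\times K$ and $A'^d\times K$ are independent whenever $A,A'$ are disjoint finite unions of bounded intervals.

A *$k$-pattern* is a surjection $a:[d]\to[k+l]$ with $l\ge0$. For a $k$-tuple $t$, let $\lambda_{a,t}$ be the image of Lebesgue measure on $\mathbb R_+^l$ under
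$$u\mapsto(z_{a(1)},\dots,z_{a(d)}),\qquad z=(t,u).$$
When $l=0$, this is a Dirac mass.

**Theorem 1 (representation).** *A random measure $\xi$ on $\mathbb R_+^d\times K$ is jointly exchangeable if and only if, on an extension of the probability space,*
$$\xi=\sum_{k=0}^d\ \sum_{k\text{-patterns }a}\ \sum_{\text{closed }k\text{-tuples }t}\lambda_{a,t}\otimes f_a(\tau(t))\qquad\text{a.s.}\tag{1}$$
*for a cascade of order $d$ and Borel functions $f_a$ with values in the Radon measures on $K$. The $f_a$ can be chosen not to depend on $U_\emptyset$ if and only if $\xi$ is dissociated.*

For $d=2$, a closed pair is a union of two closed singletons, or is born over a singleton, or is born over $\emptyset$. These are the graphon, star and isolated-edge terms of Kallenberg's formula.

In general, the closed subsets of a closed set form a topology on it. The next result shows that this topology is intrinsic and that none can be omitted.

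**Proposition 2.** *Let $1\le m\le d$, and let $\mathcal H$ be the family of closed $m$-sets having an enumeration whose type lies in a given Borel set. Almost surely, for every $E\in\mathcal H$, the proper closed subsets of $E$ are exactly the sets $E\cap E'$ with $E'\in\mathcal H\setminus\{E\}$. Every topology on $m$ points occurs in some locally finite $\mathcal H$.*

Thus exchangeable $m$-uniform hypergraphs on $\mathbb R_+$ have one kind of edge for each homeomorphism class of topologies on $m$ points. There are $3,9,33,139$ kinds for $m=2,3,4,5$.

Now regard $M_n$ as a point process on $\Delta\times K$, where $\Delta=\{0<t_1<\dots<t_m\le1\}$. Values of $g_n$ outside $K$ are denoted by $\partial$ and discarded. Convergence is in distribution, for the vague topology.

A *cascade function* is a map $F\mapsto f(F)$ on closed sets, given by a Borel function of the type that depends neither on $U_\emptyset$ nor on the enumeration of $F$.

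**Theorem 3 (all limits).** *Fix $m$ and $p_n\to\infty$, and use the cascade of order $m$.*

*(a) The possible limits of $M_n$, over all choices of sampling laws and kernels, are exactly the processes*
$$\sum_{t\in\Delta\text{ closed}}\delta_{(t,\,f(\{t_1,\dots,t_m\}))},$$
*where $f$ is a cascade function with values in $K\cup\{\partial\}$ such that a.s. only finitely many terms have marks in any given compact set.*

*(b) The possible finite limits in distribution of $\sum_{i_1<\dots<i_m\le p}g_n(x_{i_1},\dots,x_{i_m})$, with $g_n\ge0$, are exactly the a.s. finite sums*
$$\sum_{F\subseteq[0,1]\text{ closed}}f(F)$$
*with $f$ a nonnegative cascade function.*

For $m=1$, part (b) is the Lévy–Khintchine description of the infinitely divisible laws on $[0,\infty)$, with drift $f(\emptyset)$. The non-Gumbel limits in [9] are maxima of processes as in (a), with $m=2$ and the discrete topology.

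For the last theorem, let $-\infty\le v<w\le\infty$ and $K=(v,w]$, and let $g_n\le w$ be real-valued. Let $\mu:(v,w)\to[0,\infty)$ be continuous and nonincreasing, with $\mu(w-)=0$. We also write $\mu$ for the measure with this tail. Let $Z_n(t)$ be the maximum of $g_n(x_{i_1},\dots,x_{i_m})$ over $i_1<\dots<i_m\le tp$.

**Theorem 4 (Poisson criterion).** *$M_n$ converges to the Poisson process on $\Delta\times K$ with intensity $m!\,\mathrm{Leb}\otimes\mu$ if and only if, for every $x\in(v,w)$,*

1. *$P(Z_n(1)\le x)\to e^{-\mu(x)}$, and*
2. *$\liminf_{t\downarrow0}\,t^{-m}\limsup_n P(Z_n(t)>x)\le\mu(x)$.*

By the union bound, (A1) implies condition 2. So under (A1), convergence of the maximum to $e^{-\mu}$ is equivalent to Poisson convergence, and no anti-clustering condition is needed.

We do not address uniqueness of the functions in (1), or analytic criteria for a prescribed sum (1) to be locally finite. For the latter when $d=2$, see [5].

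### 1.4 Method and standard tools

As in proofs of the Aldous–Hoover theorem [1, 2, 14], we reserve half of the index set and use the links to it as latent variables. Here the relevant tuples sit at random locations, so we must work with infinite Campbell measures. The key steps are a deterministic counting bound, which replaces all moment assumptions (Lemma 7), and a single conditional kernel shared by all these measures (Lemma 8). Together they give a Mecke equation at each level.

We use these standard facts.

* Disintegration, the coding of probability kernels by uniform variables, and the transfer theorem [13].
* Mecke's theorem [15, Theorem 4.1]: for $\sigma$-finite $\Lambda$, a point process $\Pi$ is Poisson with intensity $\Lambda$ if $E\int h(z,\Pi-\delta_z)\,\Pi(dz)=\int Eh(z,\Pi)\,\Lambda(dz)$ for all $h\ge0$.
* The Harris inequality [15, Theorem 20.4]: decreasing events of a Poisson process are positively correlated.
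* Rényi's theorem: void probabilities determine the law of a simple point process.

## 2. Properties of the cascade

Almost surely, the vertices created at all births are distinct.

**(C1)** A set of at most $d$ vertices is closed if and only if it contains the birth set of each of its elements. Necessity follows by induction over the steps. For sufficiency, such a set is the union of those birth sets. Hence closed sets are stable under intersections, and under unions of size at most $d$.

**(C2)** The pairs $(U_{b(v)},\text{index of }v)$ are a.s. distinct. Their lexicographic order defines an order $\prec$ on the vertices. The type of a closed tuple determines the order $\prec$ on its entries and the types of its closed subtuples and reorderings. It also determines whether the set arose as a union or a birth. For a birth, it determines which entries form $C$ and which is each $u_i$.

**(C3)** Given $U_\emptyset$, the law of the cascade is invariant under measure-preserving bijections of $\mathbb R_+$, and its restrictions to disjoint Borel sets are independent. Both claims follow step by step from the construction. Indeed, the restriction to $A$ uses only the marks of subsets of $A$ and the births with $C\subseteq A$ and $u\in A^r$.

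Property (C3) shows that (1) is jointly exchangeable. It also shows that (1) is dissociated when $U_\emptyset$ is not used.

*Proof of Proposition 2.* Intersections are closed by (C1). Conversely, let $C\subsetneq E\subseteq[0,n)$ be closed. Choose a finite union $A\subseteq[0,n)$ of dyadic intervals with $E\cap A=C$, and put $I_i=([0,n)\setminus A)+in$ for $i\ge0$.

Fix $n$, $A$ and a closed $C\subseteq A$, and condition on the cascade in $A$. The events
$$\{\text{some }E'\in\mathcal H\text{ satisfies }E'\subseteq A\cup I_i\text{ and }E'\cap A=C\},\qquad i\ge0,$$
are then exchangeable. So a.s., if one occurs, infinitely many do. There are only countably many choices of $(n,A,C)$. In our situation the event with $i=0$ occurs, and any occurrence with $i\ge1$ gives $E\cap E'=C$.

Given a topology on $m$ points, let $\mathcal H$ consist of the closed sets with that topology, all of whose closed subsets have marks at most $1$. Induction over the steps shows that $\mathcal H$ is locally finite. To see that it is nonempty, group the points of the topology into classes with equal closure, and order the classes compatibly with inclusion of closures. Realise each class $B$ in turn by a birth over the closed set $\overline B\setminus B$. Births with mark at most $1$ exist a.s. ∎

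## 3. Reduction to countable arrays

Let $S$ be a standard Borel space with a distinguished element $0$. Let $S_1\subseteq S_2\subseteq\cdots$ be Borel sets with union $S\setminus\{0\}$.

An *array* on a set $T$ assigns a value in $S$ to each tuple of at most $d$ distinct elements of $T$. Its *edges* are the tuples with nonzero value. Its *$q$-edges* are those with value in $S_q$. Its *vertices* are the entries of its edges.

Our sets $T$ are intervals, possibly with finitely many extra points. We require that every bounded part of $T$ contain only finitely many $q$-edges, for each $q$. Viewed as counting measures, arrays form a standard Borel space.

A random array $X$ is *relabelling invariant* on a bounded interval $A$ if the law of $X|_A$ is unchanged when its vertices are moved to independent uniform positions in $A$.

Call a Radon measure *flat* if it is a countable sum of measures $\lambda_{a,t}\otimes c$. Measures $\lambda_{a,t}$ carried by different affine subspaces are mutually singular, and each subspace arises from finitely many pairs $(a,t)$. Sharing its coefficient equally among these pairs gives a unique expression
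$$\sum_{a,t}\lambda_{a,t}\otimes X_a(t).\tag{2}$$

The coefficients $X(t)=(X_a(t))_a$ form an array. Here $S_q$ consists of the families with total mass at least $1/q$ on $K_q$, where $(K_q)$ is a compact exhaustion of $K$. The map from these arrays to measures is injective and Borel. By the Lusin–Souslin theorem, its range and its inverse are Borel. All of this holds consistently on the cubes $[0,n)^d$.

**Lemma 5.** *A jointly exchangeable $\xi$ is a.s. flat. Its coefficient array is relabelling invariant on every $[0,n)$.*

*Proof.* Let $\zeta$ be the restriction of a deterministic Radon measure to $[0,n)^d\times K$. Let $V$ be the countable set of $v$ such that $\zeta\{z_i=v\}>0$ for some time coordinate $i$. Take independent uniform variables $(\sigma_v)_{v\in V}$ on $[0,n)$.

Define a random measure $R\zeta$ by transporting each point as follows. A time coordinate with value $v\in V$ becomes $\sigma_v$. The distinct coordinate values outside $V$ are replaced by independent uniform variables, which are integrated out. Then $R\zeta$ is flat, and its coefficient array is the relabelling by $\sigma$ of a deterministic array.

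Let $\pi_N$ be a uniform permutation of the dyadic intervals of length $2^{-N}$ in $[0,n)$. The images under $\pi_N$ of finitely many distinct points converge in law to independent uniform variables. By Fubini's theorem, for $\zeta^{\otimes r}$-a.e. choice of $r$ points, every coordinate value shared by two of the points lies in $V$.

Dominated convergence therefore gives
$$E\big[(\pi_N\zeta)(\varphi)^r\big]\to E\big[(R\zeta)(\varphi)^r\big],\qquad r\ge1,$$
for every continuous compactly supported $\varphi\ge0$ on $[0,n]^d\times K$. These variables are uniformly bounded, so $Ee^{-(\pi_N\zeta)(\varphi)}\to Ee^{-(R\zeta)(\varphi)}$.

Now take $\zeta$ to be the restriction of $\xi$, and integrate over its law. Exchangeability gives $\zeta\overset d=R\zeta$. Hence $\zeta$ is flat. Its array is relabelling invariant because relabelling twice has the same law as relabelling once. ∎

Pull this array back by a bijection $\mathbb R\to\mathbb R_+$ that translates unit intervals $[i,i+1)$ onto unit intervals. The law of the array is invariant under finite permutations of unit intervals. So we obtain an array on $\mathbb R$, relabelling invariant on every $[-N,N)$, whose restriction to $\mathbb R_+$ has the original law. The main work is the following statement.

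**Theorem 6.** *Let $X$ be a random array on $\mathbb R$ that is relabelling invariant on every $[-N,N)$. There is a Borel function $f$ such that $X|_{\mathbb R_+}$ has the law of the array equal to $f(\tau(t))$ on closed tuples and to $0$ elsewhere.*

## 4. Rooted arrays

Adjoin to $\mathbb R$ extra points called *roots*, numbered $1,\dots,d$. Write $\mathbb R_-=(-\infty,0)$. We use the following notation.

* For a $k$-tuple $t$, the array $\theta_tX$ is obtained from $X$ by renaming $t_i$ as root $i$, for $i\le k$.
* $\omega^-$ is the restriction of a rooted array $\omega$ to $\mathbb R_-$ and the roots.
* $Y_t=(\theta_tX)^-$ for $t\in\mathbb R_+^k$.
* $\Omega_k$ is the set of arrays on $\mathbb R_-$ and the roots in which the roots that are vertices are exactly $1,\dots,k$.
* For $k\ge1$, the map $D_k$ erases every edge containing all of the roots $1,\dots,k$.

Call $t\in\mathbb R_+^k$ *supported* if $Y_t\in\Omega_k$. There are only countably many supported tuples. Define
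$$Q_k(G)=E\sum_{t\in[0,1)^k\text{ supported}}1_G(\theta_tX),$$
and let $Q_k^-$ be the image of $Q_k$ under $\omega\mapsto\omega^-$. Both measures are invariant under permutations of the first $k$ roots. The measure $Q_0$ is the law of $X$.

An event is *$n$-local* if it depends only on the restriction to $[-n,0)$ and the roots. Let $H=H(k,n,q,L)$ be the $n$-local event that, in this restriction,

* each of the roots $1,\dots,k$ lies in a $q$-edge, and
* at most $L$ of the $q$-edges fail to contain all these roots.

For fixed $k$, these countably many events cover $\{\omega^-\in\Omega_k\}$.

Finally, choose a bijection $\phi_n:\mathbb R\to\mathbb R_-$ that translates unit intervals onto unit intervals and fixes $[-n,0)$ pointwise. Let it fix the roots, and put $(T_n\omega)(e)=\omega(\phi_ne)$. Note that $T_n\omega$ is a function of $\omega^-$.

**Lemma 7.**

*(i) $Q_k(H)<\infty$ for every $H=H(k,n,q,L)$.*

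*(ii) For every measurable $h\ge0$,*
$$E\sum_{t\in\mathbb R_+^k\text{ supported}}h(t,\theta_tX)=\int_{\mathbb R_+^k}dt\int h(t,\omega)\,Q_k(d\omega).$$

*(iii) If $G\subseteq H$ is local, then $Q_k(G\cap\cdot)$ is $T_n$-invariant for all large $n$.*

*Proof.* Let $A=[-N,N)$. Consider an event $G$ that depends only on the restriction to $A$ and the roots, and on which the roots $1,\dots,k$ are vertices of that restriction.

After relabelling, any $k$ given vertices have independent uniform positions. The array rooted at them does not depend on those positions. Hence, for Borel $B\subseteq A^k$,
$$E\sum_{t\in B}1_G(\theta_tX)=\mathrm{Leb}(B)\,\gamma_N(G),\qquad \gamma_N(G):=(2N)^{-k}E\sum_{t\in A^k}1_G(\theta_tX).\tag{3}$$
The measure $\gamma_N$ is invariant under permutations of the unit intervals of $A$.

(i) The case $k=0$ is trivial. For $k\ge1$, apply (3) with $B=[0,1)^k$ and with $B=[-n,0)^k$. This gives
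$$n^kQ_k(H)=E\,\#\{t\in[-n,0)^k:\theta_tX\in H\}.$$
Let $e$ be the number of $q$-edges of $X$ in $[-n,0)$. If $e\le2L$, at most $(2dL)^k$ tuples are counted. If $e>2L$, each counted tuple is contained in more than half of these edges. An edge contains at most $d^k$ tuples of length $k$, so at most $2d^k$ tuples are counted. The count is thus bounded by a constant.

(ii) Let $B\subseteq\mathbb R_+^k$ be bounded. By (3) and (i), the measures $E\sum_{t\in B}1_{H\cap\,\cdot}(\theta_tX)$ and $\mathrm{Leb}(B)Q_k(H\cap\cdot)$ are finite. They agree on events depending on bounded windows. Such events form a generating algebra, so the measures are equal. Now use the countable cover by the sets $H$.

(iii) Take $n$ so large that $G$ and $H$ are $n$-local. Let $G'$ depend on the window $[-N,N)$, with $N\ge n$. On this window, $\phi_n$ agrees with a permutation of the unit intervals of some larger window. By (3) for that larger window,
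$$Q_k(G\cap T_n^{-1}G')=Q_k\big(T_n^{-1}(G\cap G')\big)=Q_k(G\cap G').$$
Since $Q_k(G)<\infty$, this extends to all measurable $G'$. ∎

**Lemma 8.** *There is a single probability kernel $\Phi$ such that, for all $k$ and all measurable $g,h\ge0$,*
$$\int g(\omega^-)h(\omega)\,Q_k(d\omega)=\int g(y)\,\Phi h(y)\,Q_k^-(dy),\tag{4}$$
*and, for $k\ge1$,*
$$\int g(\omega^-)h(D_k\omega)\,Q_k(d\omega)=\int g(y)\,\Phi h(D_ky)\,Q_k^-(dy).\tag{5}$$

*Proof.* First let $P'\le P$ be finite $T_n$-invariant measures, and let $\rho=dP'/dP$. Then
$$\int\rho\,(\rho\circ T_n)\,dP=\int\rho\circ T_n\,dP'=\int\rho\,dP'=\int\rho^2\,dP=\int(\rho\circ T_n)^2\,dP.$$
So $\rho=\rho\circ T_n$ a.e. In particular, $\rho$ has a $[0,1]$-valued version that is a function of $\omega^-$.

Fix a countable algebra of local events generating $\sigma(\omega^-)$. List the measures $Q_k(H\cap G\cap\cdot)$, for all $k$, all $H=H(k,n,q,L)$ and all $G$ in this algebra. For $k\ge1$, also list their images under $D_k$.

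Rescale the listed measures $P_1,P_2,\dots$ so that $P=\sum_iP_i$ is finite. Each $P_i$ is $T_n$-invariant for large $n$, by Lemma 7(iii) and because $D_k$ commutes with $T_n$.

By the first paragraph, for $i\le N$ the density $\rho_{i,N}$ of $P_i$ with respect to $P_1+\dots+P_N$ can be taken to be a $[0,1]$-valued function of $\omega^-$. In total variation,
$$\|P_i-\rho_{i,N}P\|\le\sum_{l>N}\|P_l\|\to0.$$
Thus $dP_i/dP$ is also a function of $\omega^-$.

Let $\Phi$ be the conditional law of $\omega$ given $\omega^-$ under $P$. It is then this conditional law under every $P_i$ as well. Since $(D_k\omega)^-=D_k(\omega^-)$, both (4) and (5) hold for $g=1_{H\cap G}$. A monotone class argument within each $H$ completes the proof. ∎

For $0\le j\le k$ and $k\ge1$, put
$$\Omega_{k,j}=\{y\in\Omega_k:D_ky\in\Omega_j\}.$$
We next disintegrate $Q_k^-$ on these sets.

**The case $j<k$.** If $t=(s,u)$ with $s$ of length $j$, and $Y_t\in\Omega_{k,j}$, then $s$ is supported and $D_kY_t=Y_s$. Hence the $D_k$-image of $Q_k^-|_{\Omega_{k,j}}$ is absolutely continuous with respect to $Q_j^-$.

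By Lemma 7(i), both $Q_k^-$ and $Q_j^-$ are $\sigma$-finite. Split $Q_k^-|_{\Omega_{k,j}}$ into finite pieces. Disintegrate each piece over $D_k$, and multiply by the density of its image with respect to $Q_j^-$. This gives a countable sum $\nu_{k,j}$ of finite kernels with
$$\int_{\Omega_{k,j}}h(D_ky,y)\,Q_k^-(dy)=\int Q_j^-(dw)\int h(w,y)\,\nu_{k,j}(w,dy).\tag{6}$$

**The case $j=k$.** We have $D_k^{-1}H\subseteq H$. So the $D_k$-image of $Q_k^-|_{\Omega_{k,k}}$ is $\sigma$-finite, by Lemma 7(i). Disintegration over $D_k$ therefore gives a *probability* kernel $\kappa_k(w,dy)$.

By averaging over finite groups, we make $\kappa_k$ equivariant under permutations of the first $k$ roots. Likewise, we make $\nu_{k,j}$ equivariant under those permutations that preserve $\{1,\dots,j\}$.

Let $X^t$ be the array obtained from $X$ by erasing every edge that contains all entries of $t$.

**Lemma 9.** *For $j<k$ and measurable $h\ge0$,*
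$$E\sum_{t:\,Y_t\in\Omega_{k,j}}h(t,Y_t,X^t)=E\sum_{s\in\mathbb R_+^j\text{ supported}}\int_{\mathbb R_+^{k-j}}du\int h((s,u),y,X)\,\nu_{k,j}(Y_s,dy).\tag{7}$$
*Moreover,*
$$E\sum_{t:\,Y_t\in\Omega_{k,k}}h(t,Y_t,X^t)=E\sum_{t:\,Y_t\in\Omega_{k,k}}\int h(t,y,X^t)\,\kappa_k(D_kY_t,dy).\tag{8}$$

*Proof.* Let $\iota_t\omega$ be the array obtained by renaming root $i$ as $t_i$. This makes sense when no $t_i$ is already a vertex of $\omega$, hence for a.e. $t$. We have $X=\iota_t\theta_tX$ and $X^t=\iota_tD_k\theta_tX$.

By Lemma 7(ii) and (5), for $j\le k$ the left-hand side equals
$$\int dt\int_{\Omega_{k,j}}Q_k^-(dy)\int\Phi(D_ky,d\omega)\,h(t,y,\iota_t\omega).\tag{9}$$
For $j<k$, equation (6) turns this into
$$\int ds\,du\int Q_j^-(dw)\,\Phi(w,d\omega)\int\nu_{k,j}(w,dy)\,h\big((s,u),y,\iota_{(s,u)}\omega\big).$$
By (4), $Q_j^-(dw)\Phi(w,d\omega)$ is the image of $Q_j$ under $\omega\mapsto(\omega^-,\omega)$. Under $Q_j$, the roots beyond $j$ are not vertices, so $\iota_{(s,u)}\omega=\iota_s\omega$. Lemma 7(ii), applied with $j$ roots, gives (7).

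For $j=k$, the definition of $\kappa_k$ shows that (9) is unchanged when $y$ is resampled from $\kappa_k(D_ky,\cdot)$. This is (8). ∎

## 5. Proof of the representation

The *trace* of an edge is the set of its entries in $\mathbb R_+$. Let $X_k$ be the array that keeps only the edges whose trace has at most $k$ elements. Thus $X_0=X|_{\mathbb R_-}$ and $X_d=X$.

Fix $k\ge1$. The *base* of a $k$-set $F\subseteq\mathbb R_+$ is the union of all traces properly contained in $F$. It is determined by $X_{k-1}$. Call $F$ *covered* if its base is $F$. Call it *fresh* if it is a trace and is not covered.

Enumerate a covered set in increasing order. Enumerate a fresh set as $(s,u)$, where $s$ lists its base and $u$ lists the rest, both in increasing order. Put
$$\Pi=\sum_{\text{fresh }(s,u)}\delta_{((s,u),\,Y_{(s,u)})}.$$
Then $X_k$ is determined by $X_{k-1}$, by $\Pi$, and by the $Y_t$ for covered $t$.

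**Lemma 10.** *Given $X_{k-1}$, the process $\Pi$ is Poisson with intensity*
$$\Lambda=\sum_{j<k}\ \sum_{\substack{s\in\mathbb R_+^j\text{ supported}\\ \text{and increasing}}}\delta_s\otimes1\{u\text{ increasing}\}\,du\otimes\nu_{k,j}(Y_s,\cdot).$$
*Given $X_{k-1}$ and $\Pi$, the $Y_t$ for covered $t$ are independent, with laws $\kappa_k(D_kY_t,\cdot)$. These laws and $\Lambda$ are functions of $X_{k-1}$.*

*Proof.* The last sentence follows from the definitions.

Passing from $X$ to $X^t$ changes neither $X_{k-1}$ nor the $Y_{t'}$ belonging to other $k$-sets. If $t$ is fresh, it removes exactly the corresponding point from $\Pi$. So (7), summed over $j<k$, gives
$$E\int h(z,X_{k-1},\Pi-\delta_z)\,\Pi(dz)=E\int h(z,X_{k-1},\Pi)\,\Lambda(dz).$$
Both sides define $\sigma$-finite measures, because $E\Pi\le\mathrm{Leb}\otimes Q_k^-$. By uniqueness of disintegration, the identity holds conditionally on almost every value of $X_{k-1}$. Mecke's theorem proves the first claim.

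List the covered tuples $t^1,t^2,\dots$ measurably in $X_{k-1}$. The indicator of $\{t=t^i\}$ is a function of $(t,X^t)$. Inserting it in (8) shows that, given $X^{t^i}$, the variable $Y_{t^i}$ has law $\kappa_k(D_kY_{t^i},\cdot)$. The array $X^{t^i}$ determines $X_{k-1}$, $\Pi$ and all the other $Y_{t^l}$. This proves the second claim. ∎

*Proof of Theorem 6.* From steps $0,\dots,k$ of the cascade we construct an array $X'_k$ with three properties.

1. $X'_k\overset d=X_k$.
2. Every trace of $X'_k$ is closed.
3. For closed tuples $t$ of length at most $k$, the array $Y'_t=(\theta_tX'_k)^-$ is a fixed Borel function of $\tau(t)$.

For $k=0$, generate $X'_0$ from $U_\emptyset$.

Suppose $X'_{k-1}$ has been constructed. Choose a Borel map $c(w,\cdot)$ sending Lebesgue measure on $[0,1]$ to $\kappa_k(w,\cdot)$.

For $j<k$, choose a Borel map $c_j(w,\cdot)$ on $\mathbb R_+$, allowed to take an extra value $\partial$, such that the image of Lebesgue measure off $\partial$ is $\nu_{k,j}(w,\cdot)/(k-j)!$. To obtain it, write this kernel as a sum of finite kernels and code them on consecutive intervals whose lengths are their masses.

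Now add edges with traces of size $k$ as follows.

*Covered sets.* Let $F$ be covered in $X'_{k-1}$. By property 2, it is a union of smaller closed sets, so it receives a uniform mark $U_F$ at step $k$. Let $t$ enumerate $F$ in the order $\prec$, and put $w=(\theta_tX'_{k-1})^-$. Add the edges with trace $F$ that make $Y'_t=c(w,U_F)$. This is consistent, since $D_kc(w,U_F)=w$ a.s.

*Fresh sets.* Let $C$ be supported in $X'_{k-1}$, with $|C|=j<k$. It is a union of traces, hence closed. Let $s$ enumerate it in the order $\prec$. For each birth $(u,x)$ over $C$ at step $k$ with $c_j(Y'_s,x)\ne\partial$, add the edges that make $Y'_{(s,u)}=c_j(Y'_s,x)$. This is consistent, since the $u_i$ are new vertices and $D_kc_j(Y'_s,x)=Y'_s$ a.s.

Add nothing else.

Condition on the first $k-1$ steps, and reorder all tuples as in Lemma 10. By equivariance, the covered sets receive independent values with the laws prescribed there. By equivariance and the Poisson mapping theorem, the fresh sets form an independent Poisson process with intensity $\Lambda$. Here sorting $u$ cancels the factor $1/(k-j)!$. Lemma 10 now gives property 1.

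Property 2 holds by construction.

For property 3, let $t$ be a closed $k$-tuple. The edges of $Y'_t$ that miss some of the $k$ roots come from proper closed subtuples. They are determined by $\tau(t)$, by induction. By (C2), every other ingredient in the two rules above is also determined by $\tau(t)$.

At $k=d$, we have $X'_d\overset d=X$. For a tuple $t$ in $\mathbb R_+$, the value $X'_d(t)$ vanishes unless $t$ is closed. If $t$ is closed, this value can be read from $Y'_t$. ∎

*Proof of Theorem 1.* Lemma 5, equation (2) and Theorem 6 give (1) in distribution. The transfer theorem makes it an almost sure identity.

Suppose $\xi$ is dissociated. Let $\varphi$ be a bounded measurable function of its restriction to $[0,n)^d\times K$. Let $\varphi'$ be the same function of the translated restriction to $[n,2n)^d\times K$. By (C3), they are i.i.d. given $U_\emptyset$. Hence
$$\operatorname{Var}E[\varphi\mid U_\emptyset]=\operatorname{Cov}(\varphi,\varphi')=0.$$
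So the conditional law of $\xi$ given $U_\emptyset$ is a.s. constant. Fix $U_\emptyset$ at a typical value in the $f_a$, and apply transfer again. The converse statements were proved in Section 2. ∎

**Remark.** Theorem 1 also classifies *separately* exchangeable measures, where each coordinate may be permuted independently. Partition $\mathbb R_+$ into $d$ infinite unions $A_1,\dots,A_d$ of unit intervals, and identify each with $\mathbb R_+$. A separately exchangeable measure is jointly exchangeable, and it has the law of its own restriction to $A_1\times\dots\times A_d$. Conversely, every such restriction of (1) is separately exchangeable.

## 6. All limits of symmetric statistics

Let $G_n$ be a symmetric measurable function of $m$ arguments, with values in the Radon measures on $K$. Let $s_1<s_2<\cdots$ be a Poisson process of rate $p$, independent of the sample. Summing over all tuples of distinct positive integers, define
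$$\xi_n=\sum_i\delta_{(s_{i_1},\dots,s_{i_m})}\otimes G_n(x_{i_1},\dots,x_{i_m}).$$
Define $\xi_n^\circ$ in the same way, with $i/p$ in place of $s_i$.

**Lemma 11.** *Suppose that $\xi_n^\circ(B\times K')$ is tight for one compact box $B\subseteq\Delta$ of positive volume and every compact $K'\subseteq K$. Then $\xi_n$ and $\xi_n^\circ$ are tight and have the same limits along subsequences.*

*Each limit $\xi$ is jointly exchangeable and dissociated. It a.s. gives no mass to the diagonals $\{z_i=z_j\}$, $i\neq j$, or to any fixed hyperplane $\{z_i=c\}$. If every value of $G_n$ is zero or a Dirac mass, then $\xi$ is a point process with at most one point above each time tuple.*

*Proof.* For $T\ge1$, put $W=\xi_n^\circ([0,T]^m\times K')$ and $W'=\xi_n^\circ(B\times K')\le W$. Symmetry gives $E[W'\mid W]\ge cW$ for large $n$, with $c=c(B,T)>0$. Therefore
$$P(W'\ge cW/2\mid W)\ge c/2,$$
and $W$ is tight. Also, $\max_{i\le Tp}|s_i-i/p|\to0$ in probability for every $T$. So $\xi_n(\varphi)-\xi_n^\circ(\varphi)\to0$ in probability for continuous compactly supported $\varphi$. This proves the first assertion.

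The pairs $(s_i,x_i)$ form a Poisson process that is homogeneous in time. Hence $\xi_n$ is jointly exchangeable and dissociated.

Given the unordered sample with times in $[0,T]$, those times are independent and uniform. So the expected proportion of $\xi_n([0,T]^m\times K')$ lying within distance $\varepsilon$ of a diagonal or a fixed hyperplane is $O(\varepsilon)$, uniformly in $n$. Thus $\xi$ does not charge these sets. Interval permutations and restrictions are then a.s. continuous at $\xi$, so exchangeability and dissociation pass to the limit.

In the Dirac case, the points in $[0,T]^m\times K'$ involve a tight number of independent uniform times. Their smallest gap is bounded away from zero in probability. So distinct time tuples cannot merge in the limit. ∎

The converse part of Theorem 3 uses a sampling argument of the kind used for graphs in [4].

**Lemma 12.** *Let $(A_i)$ be random elements of a Polish space, indexed by the $m$-subsets of $\mathbb N$. Suppose that their joint law is invariant under finite permutations of $\mathbb N$, and that restrictions to disjoint finite sets are independent. For each $p$, the law of the restriction to $[p]$ is a weak limit of laws of arrays $(g(x_{i_1},\dots,x_{i_m}))$, with $g$ deterministic and symmetric and the $x_i$ i.i.d. on a finite set.*

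*Proof.* Let $x_1,\dots,x_p$ be independent and uniform on $[L]$. Use $A$ itself as the kernel, with a fixed value on repeated arguments.

Given $A$, the expectation of a bounded test function of the sampled array is an average over $[L]^p$. Its mean is within $O(1/L)$ of the desired expectation. Its variance is $O(1/L)$, because terms with disjoint index sets are independent.

Along $L=2^r$, these averages therefore converge a.s., simultaneously for a countable convergence-determining class. Fix one realisation of $A$ for which they do. ∎

*Proof of Theorem 3(a).* Suppose $M_n\to M$. Apply Lemma 11 with $G_n=\delta_{g_n}$, where $\delta_\partial=0$. Then $M$ has the law of a limit $\xi$ restricted to $\Delta\times K$.

Represent $\xi$ by (1), without $U_\emptyset$. The terms with $l\ge1$ vanish because $\xi$ is atomic. Those with $l=0$ and $k<m$ vanish because they live on diagonals. So $\xi$ is carried by closed $m$-tuples, and its part above $t$ is a function of $\tau(t)$.

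This part is zero or a Dirac mass. By the symmetry of $\xi$, it is the same for all enumerations. Evaluating at the enumeration in the order $\prec$ gives the required cascade function.

Conversely, let $f$ be given, and put $I_i=((i-1)/p,i/p]$. Set $A_{\{i_1,\dots,i_m\}}=f(F)$ if there is exactly one closed $m$-set $F$ with $f(F)\in K_q$ that meets each of $I_{i_1},\dots,I_{i_m}$. Otherwise set it equal to $\partial$. By (C3), Lemma 12 applies to this array.

As $p\to\infty$, the associated point process converges a.s. to the part of the desired process with marks in $K_q$. Letting $q\to\infty$ recovers the whole process. Lemma 12 and a diagonal choice finish the proof. ∎

*Proof of Theorem 3(b).* Take $K$ to be a point and $G_n=g_n$. By Lemma 11, any finite limit has the law of $\xi([0,1]^m)/m!$, with $\xi$ jointly exchangeable and dissociated. In (1), $\lambda_{a,t}([0,1]^m)$ is the indicator that all entries of $t$ lie in $[0,1]$. Collecting the terms belonging to each closed set gives the stated form.

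Conversely, given $f$, put $\xi=\sum_Ff(F)\lambda_F$. Here $\lambda_F$ is the average over coordinate permutations of $\delta_t\otimes\mathrm{Leb}^{m-|F|}$, where $t$ enumerates $F$.

Every cube is covered by finitely many sets $A^m$ with $A$ a finite union of intervals of total length at most $1$. So $\xi$ is locally finite, by (C3). It does not charge diagonals.

The array $A_{\{i_1,\dots,i_m\}}=m!\,\xi(I_{i_1}\times\dots\times I_{i_m})$ satisfies the hypotheses of Lemma 12. Its sum over the $m$-subsets of $[p]$ converges a.s. to $\xi([0,1]^m)=\sum_{F\subseteq[0,1]}f(F)$. A diagonal choice finishes the proof. ∎

## 7. Proof of Theorem 4

**Necessity.** Suppose $M_n$ converges to the stated Poisson process. By Lemma 11, no points escape to the boundary of $\Delta$. Hence
$$P(Z_n(t)\le x)\to e^{-t^m\mu(x)},\qquad 0<t\le1,\tag{10}$$
which gives both conditions.

**Sufficiency.** Let $N_n$ be the number of $m$-subsets of $[p]$ on which $g_n$ exceeds $x$. Fix an integer $R$, and select $N_n\wedge R$ of these subsets.

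A uniform $\lfloor tp\rfloor$-subset of $[p]$ contains a given $m$-set with probability $t^m+o(1)$. It contains two given distinct $m$-sets with probability at most $t^{m+1}$. Exchangeability and Bonferroni's inequality give
$$P(Z_n(t)>x)\ge(t^m+o(1))\,E(N_n\wedge R)-R^2t^{m+1}.$$
By condition 2,
$$\limsup_nE(N_n\wedge R)\le\mu(x)\qquad\text{for every }R.\tag{11}$$
So $N_n$ is tight, and Lemma 11 applies.

Let $M$ be a subsequential limit of $M_n$, and let $\eta$ be its mean measure. The process $M$ is simple. With $E_x=\Delta\times(x,w]$, inequality (11) gives $\eta(E_x)\le\mu(x)$. By relabelling invariance (Lemma 5), $\eta=m!\,\mathrm{Leb}\otimes\mu'$ for some measure $\mu'$. Fix $x$ with $\mu'\{x\}=0$.

The events $\{\xi_n(D)=0\}$ are decreasing in the Poisson process $(s_i,x_i)$. Apply the Harris inequality and pass to the limit. For $\eta$-continuity sets $D,D'\subseteq E_x$, this gives
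$$P(M(D\cup D')=0)\ge P(M(D)=0)\,P(M(D')=0).$$

Slice $D$ in time into continuity sets $D_i$ of small $\eta$-measure. Then $P(M(D)=0)\ge\prod_i(1-\eta(D_i))$. Refining the slices yields
$$P(M(D)=0)\ge e^{-\eta(D)}.$$
Together with condition 1, these bounds give
$$e^{-\mu(x)}=P(M(E_x)=0)\ge P(M(D)=0)\,P(M(E_x\setminus D)=0)\ge e^{-\eta(E_x)}\ge e^{-\mu(x)}.$$

Equality must hold throughout. Hence $\eta(E_x)=\mu(x)$, and $P(M(D)=0)=e^{-\eta(D)}$ for every continuity set $D\subseteq E_x$.

This holds for all but countably many $x$. So $\mu'=\mu$, and $M$ is Poisson by Rényi's theorem. All subsequential limits thus have the stated law. ∎

**Remark.** By (10), the running maximum evolves on the time scale $t^m$. This corrects the time scale $t$ used for the extremal process and record times in [10, Section 2].
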